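\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}^{N-1}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}

\begin{document}

\title{Blow-up of solutions to hyperviscous conservation laws\\
and sharpness of the energy critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions to the conservation law
$\partial_tu+(-\Delta)^{d/2}u+\partial_{x_1}|u|^p=0$ dissipate their $L^2$ norm.
For $d>N$ this excludes singularities if $p\le p_*:=1+2(d-1)/N$.
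We prove that, in every dimension $N$, smooth and compactly supported initial data can blow up in finite time
when the order $d$ is large and $p$ is sufficiently supercritical.
In one dimension the threshold $p_*$ is asymptotically sharp:
for any $\epsilon>0$ and all large $d$, blow-up occurs for every $p\ge(1+\epsilon)p_*$.
We also obtain gradient blow-up for hyperviscous Hamilton--Jacobi equations without boundary,
blow-up for modified Kuramoto--Sivashinsky equations,
and the failure of $L^\infty$ bounds in the vanishing hyperviscosity method.
\end{abstract}

\section{Introduction}

Let $\Omega$ be either $\R^N$ or the torus $\T^N=\R^N/\Z^N$, where $N\ge1$.
We study the scalar conservation law with dissipation of order $d$,
\begin{equation}
\tag{P}
\left\{
\begin{array}{ll}
\partial_tu+(-\Delta)^{\frac d2}u+\partial_{x_1}|u|^p=0,\quad & x\in\Omega,\ t>0,\\[3pt]
u(x,0)=\phi(x), & x\in\Omega,
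\end{array}
\right.
\end{equation}
where $d>1$ and $p>1$. Its solutions satisfy the energy identity
\begin{equation}
\label{eq:energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|(-\Delta)^{\frac d4}u(s)\|_{L^2}^2\,ds=\|\phi\|_{L^2}^2 .
\end{equation}
Set
\begin{equation}
\label{eq:kappa}
\kappa:=\frac{d-1}{p-1},\qquad \beta:=\frac{\kappa}{d},\qquad p_*:=1+\frac{2(d-1)}{N}.
\end{equation}
The equation in $\R^N$ is invariant under the scaling $u\mapsto\ell^\kappa u(\ell x,\ell^dt)$.
This scaling preserves the energy exactly when $\kappa=N/2$, that is, when $p=p_*$.
We ask whether a smooth solution can become singular in the supercritical case $p>p_*$.
This is a scalar counterpart of the regularity problem for the Navier--Stokes equations with
dissipation $(-\Delta)^{d/2}$.
Indeed, for $N=3$ and $p=2$ the relation $p=p_*$ gives the order $d=5/2$ of Lions~\cite{Lions}.
The following is known.
\begin{itemize}
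\item[(a)]
If $1<d\le2$, the maximum principle holds and bounded initial data give global solutions for every $p$ \cite{DGV}.
The same is true of Lipschitz data for Hamilton--Jacobi equations \cite{DI}.
For orders $d<1$ shocks may form, but the solution stays bounded \cite{ADV,KNS}.
\item[(b)]
If $d>2$, there is no maximum principle.
Ishige, Kawakami, and Okabe \cite{IKO} constructed solutions with singular initial data for a class of
equations of arbitrary order, which contains (P) and the viscous Hamilton--Jacobi equation.
Their remarks on the global continuation of large solutions are confined to $d\le2$.
Galaktionov, Mitidieri, and Pohozaev \cite{GMP} studied (P) for even $d$, with an additional backward diffusion,
and deduced global existence for subcritical $p$ from the $L^2$ bound.
Tadmor \cite{Tadmor} proved that vanishing hyperviscosity selects the entropy solution of a convex conservation law,
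under the assumption that the approximate solutions are bounded.
\item[(c)]
Blow-up for higher-order equations of this type has been proved in domains with boundary \cite{BBT,GMP}.
Such results depend on the boundary conditions and do not carry over to $\R^N$ or $\T^N$; see \cite{LT}.
Blow-up in the presence of an energy identity is also known for dyadic and averaged models of the
Navier--Stokes equations \cite{Ch,Tao}.
\end{itemize}
As far as we know, no singularity arising from smooth data has been found for problem~(P), for any $d>1$, $p>1$, and $N\ge1$.
In this paper we construct such singularities.
The solution itself becomes unbounded, which cannot happen either for $d\le2$ or for the inviscid equation.

We fix some notation. Let $S(t):=e^{-t(-\Delta)^{d/2}}$ and $\partial_1:=\partial_{x_1}$.
We regard functions on $\T^N$ as periodic functions on $\R^N$, and we take $[-1/2,1/2)^N$ as the fundamental domain.
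We write $B(x,r)$ for the open ball and $e_1:=(1,0,\dots,0)$.

\begin{definition}
\label{Def:1}
{\rm (i)} A solution to {\rm (P)} in $\Omega\times[0,T)$ is a function $u\in C([0,T);BUC(\Omega))$ such that
$$
u(t)=S(t)\phi-\int_0^t\partial_1S(t-s)|u(s)|^p\,ds,\qquad 0\le t<T.
$$
Solutions to the other equations in this paper are defined in the same way by the Duhamel formula.
We say that $u$ blows up at $T<\infty$ if $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.

\noindent
{\rm (ii)} A profile is a function $U\in C(\R^N)$, $U\not\equiv0$, which is odd in $y_1$ and satisfies
$|U(y)|\le C(1+|y|)^{-\kappa}$ and
\begin{equation}
\label{eq:profile}
U(y)=-d\int_0^1q^{\kappa-1}\big[\partial_1S(1-q^d)|U|^p\big](qy)\,dq,\qquad y\in\R^N.
\end{equation}
\end{definition}
Solutions are unique.
If $p$ is an even integer, then the flux is a polynomial, and a solution with $\phi\in C_c^\infty(\Omega)$ is smooth as long as it exists.
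Equation~\eqref{eq:profile} says that $(T-t)^{-\beta}U((T-t)^{-1/d}x)$ is a backward self-similar solution (see Lemma~\ref{Lem:ss}).

Our first theorem shows that, in one dimension and for large orders,
the energy identity gives essentially the whole range of global regularity.

\begin{theorem}
\label{Thm:1}
Let $N=1$, so that $p_*=2d-1$.
For any $\epsilon>0$ there exists $d_0>2$ such that the following hold for every real $d\ge d_0$.
\begin{itemize}
\item[{\rm (a)}]
If $1<p\le p_*$, then problem~{\rm (P)} has a global-in-time solution for every $\phi\in C_c^\infty(\Omega)$.
\item[{\rm (b)}]
If $p\ge(1+\epsilon)p_*$, then there exists $\phi\in C_c^\infty(\Omega)$ whose solution $u$ blows up at a finite time $T$.
The function $(T-t)^\beta\|u(t)\|_{L^\infty}$ has a positive finite limit as $t\to T$,
and $u$ stays bounded outside any neighborhood of the origin.
\end{itemize}
\end{theorem}
Assertion~(a) is classical and is stated for comparison; see Proposition~\ref{Prop:global}.
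In higher dimensions we have:

\begin{theorem}
\label{Thm:2}
Let $N\ge2$. There exist $d_0>2$ and $K>1$, depending only on $N$, such that
the conclusion of Theorem~{\rm\ref{Thm:1}~(b)} holds whenever $d\ge d_0$ and $p\ge Kp_*$.
\end{theorem}

These theorems follow from two results. The first one is the core of the paper.

\begin{theorem}
\label{Thm:3}
If $N=1$, let $\kappa_0$ be any number in $(0,1/2)$.
If $N\ge2$, let $\kappa_0>0$ be sufficiently small, depending on $N$.
Then there exists $d_0$ such that a profile exists whenever $d\ge d_0$ and $0<\kappa\le\kappa_0$.
\end{theorem}

A profile of this kind need not have finite energy.
The second result produces localized solutions, and it allows lower-order terms. Consider
\begin{equation}
\tag{E}
\partial_tu+(-\Delta)^{\frac d2}u+\partial_1|u|^p=\lambda(-\Delta)^{\frac\gamma2}u+\partial_1g(u),\qquad x\in\Omega,\ t>0,
\end{equation}
where $\lambda\in\R$, $0\le\gamma\le d/2$, and $g\in C^1(\R)$ satisfies $g(0)=0$ and $|g'(s)|\le C(1+|s|)^{p-2}$.

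\begin{theorem}
\label{Thm:4}
Let $p>d\ge2$ and let $U$ be a profile. There exists $\delta>0$ with the following property.
For every sufficiently small $T>0$ there exist $\phi\in C_c^\infty(\Omega)$ and a solution $u$ to {\rm (E)} in $\Omega\times[0,T)$
with $u(0)=\phi$ such that
\begin{equation}
\label{eq:asym}
\Big|u(x,t)-(T-t)^{-\beta}U\big((T-t)^{-\frac1d}x\big)\Big|\le C(T-t)^{-\beta+\delta},\qquad 0\le t<T,
\end{equation}
for all $x$ in $\R^N$ or in the fundamental domain, respectively.
The solution stays bounded outside any neighborhood of the origin.
If $g$ is even, then $\phi$ can be chosen odd in $x_1$.
\end{theorem}

\begin{remark}
{\rm
(i) Regarded as functions on $\T^N$, the solutions of Theorem~\ref{Thm:1} give blow-up in every dimension
for $p\ge(1+\epsilon)(2d-1)$, with $d_0$ independent of $N$.

(ii) For $\Omega=\R$, by scaling, the data in Theorem~\ref{Thm:1}~(b) can be made arbitrarily small in $L^2$.
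Alternatively, they can be made arbitrarily small in $L^\infty$.

(iii) We do not compute $d_0$, and the case $d=4$ remains open.
We do not claim that $K$ in Theorem~\ref{Thm:2} can be taken close to $1$.
The proof uses the evenness of the flux, and it does not cover the flux $|u|^{p-1}u$.
}
\end{remark}

Let us explain the proof of Theorem~\ref{Thm:3}. We let $d\to\infty$ with $\kappa$ bounded, so that $p\to\infty$ as well.
The linear operator in \eqref{eq:profile} then involves only a sharp cut-off at frequency one,
while $|U|^p$ concentrates at the points where $|U|$ is largest.
We therefore place two equal point masses at $\pm be_1$, compute the response of the linear operator,
and look for $b$ such that the modulus of the response is largest exactly at $\pm be_1$.
In one dimension we find such a $b$ for every $\kappa<1/2$; the critical exponent enters through identity~\eqref{eq:key}.
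The Schauder--Tychonoff theorem then yields a true profile.

That hyperviscosity of large order acts as a spectral truncation was pointed out by Frisch et al.\ \cite{F}.
A large power also serves as the parameter in the recent construction \cite{OAI} of self-similar blow-up
for a defocusing Schr\"odinger equation.
The proof of Theorem~\ref{Thm:4} follows the familiar idea of cutting off a profile and correcting the data
in finitely many directions; see e.g.\ \cite{CRS,MRRS}.

Section~2 contains the local theory and the subcritical case.
In Section~3 we study the response to point masses, and in Section~4 we prove Theorem~\ref{Thm:3}.
The remaining theorems are proved in Section~5.
Section~6 gives applications to three related problems.

\section{Preliminaries}

The kernel $G(x,t)=t^{-N/d}G(t^{-1/d}x,1)$ of $S(t)$ is smooth.
As is well known, for $d>1$ and $\gamma\ge0$ the functions
$(1+|x|)G(x,1)$, $(1+|x|)\nabla G(x,1)$, and $(-\Delta)^{\gamma/2}G(x,1)$ are integrable. Hence
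\begin{equation}
\label{eq:S}
\|S(t)\|\le C,\qquad \|\partial_1S(t)\|\le Ct^{-\frac1d},\qquad \|(-\Delta)^{\frac\gamma2}S(t)\|\le Ct^{-\frac\gamma d}
\end{equation}
as operators on $L^r$, $1\le r\le\infty$, and
\begin{equation}
\label{eq:tail}
\int_{|x|\ge\rho}\big(|G(x,t)|+|\nabla G(x,t)|\big)\,dx\le\frac C\rho,\qquad \rho>0,\ 0<t\le1.
\end{equation}
We shall often use the relations
\begin{equation}
\label{eq:exp}
\kappa p=\kappa+d-1,\qquad \beta p=\beta+1-\frac1d.
\end{equation}

Let $\phi\in C_c^\infty(\Omega)$.
By \eqref{eq:S} and the contraction mapping theorem, a solution to (P) is unique, and it can be continued from any time $t$
for a time $c\|u(t)\|_{L^\infty}^{-1/\beta}$.
Thus, if the maximal existence time $T$ is finite, then
\begin{equation}
\label{eq:lower}
\|u(t)\|_{L^\infty}\ge c(T-t)^{-\beta},\qquad 0\le t<T.
\end{equation}
Since $\||u|^p\|_{H^1}\le p\|u\|_{L^\infty}^{p-1}\|u\|_{H^1}$, the Picard iterates are also bounded in $H^1$.
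So $\partial_1|u|^p$ is bounded in $L^2$ on compact subintervals of $[0,T)$.
By the Plancherel theorem, $\partial_tu$ and $(-\Delta)^{d/2}u$ belong to $L^2_{\rm loc}([0,T);L^2)$.
Then \eqref{eq:energy} follows from $\int u\,\partial_1|u|^p\,dx=0$.
For even integers $p$, the same argument in $H^k$ shows that $u$ is smooth.
The next proof is Leray's argument \cite{Leray}.

\begin{proposition}
\label{Prop:global}
Let $d>N$ and $1<p\le p_*$. Then problem~{\rm (P)} has a global-in-time solution for every $\phi\in C_c^\infty(\Omega)$.
\end{proposition}
\begin{proof}
Assume that $T<\infty$.
By \eqref{eq:energy} and the inequality $\|u\|_{L^\infty}\le C\|u\|_{L^2}^{1-N/d}\|u\|_{H^{d/2}}^{N/d}$,
the function $\|u(t)\|_{L^\infty}^{2d/N}$ is integrable on $(0,T)$.
By \eqref{eq:lower}, so is $(T-t)^{-2\kappa/N}$. This is impossible, since $\kappa\ge N/2$.
\end{proof}

\begin{lemma}
\label{Lem:ss}
Let $U$ be a profile. Then
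\begin{equation}
\label{eq:ustar}
u_*(x,t):=(1-t)^{-\beta}U\big((1-t)^{-\frac1d}x\big)
\end{equation}
is a solution to {\rm (P)} in $\R^N\times[0,1)$ with $\phi=U$, and $|u_*(x,t)|\le C|x|^{-\kappa}$.
\end{lemma}
\begin{proof}
Let $s=1-q^{-d}$, where $0<q<1$. Then $|u_*(x,s)|^p=q^{\kappa p}|U(qx)|^p$, and so
$$
\big[\partial_1S(-s)|u_*(s)|^p\big](y)=q^{\kappa p+1}\big[\partial_1S(1-q^d)|U|^p\big](qy).
$$
By \eqref{eq:exp}, equation~\eqref{eq:profile} is therefore the identity
$u_*(t)=-\int_{-\infty}^t\partial_1S(t-s)|u_*(s)|^p\,ds$ at $t=0$.
The integral converges absolutely in $L^\infty$.
By scaling the identity holds for all $t<1$, and the semigroup property gives the first assertion.
The second one follows from the decay of $U$.
\end{proof}

\section{Approximate profiles}

In Sections~3 and 4 we assume that $0\le\kappa\le1/2$ and $d\ge2N+10$.
In these two sections the constants $C$ are independent of $d$, $p$, and $\kappa$.
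Let $H:=\{y\in\R^N:y_1>0\}$, and write $\bar y:=(y_1,-y')$ for $y=(y_1,y')$.
We call a function $\psi$ \emph{symmetric} if $\psi(-y)=-\psi(y)$ and $\psi(\bar y)=\psi(y)$.
Such a function is odd in $y_1$. For $\psi\in C^1(\R^N)$ set
$$
\|\psi\|_\kappa:=\max\Big\{\sup_y\,(1+|y|)^\kappa|\psi(y)|,\ \sup_y|\nabla\psi(y)|,\ {\rm Lip}(\nabla\psi)\Big\}.
$$
For $y,z\in\R^N$ define
\begin{equation}
\label{eq:Phid}
\Phi_z^d(y):=-\frac1{|\Sp|}\int_0^1q^{\kappa-1}\int_{\R^N}\zeta_1\sin(qy\cdot\zeta)\cos(z\cdot\zeta)\,e^{-(1-q^d)|\zeta|^d}\,d\zeta\,dq,
\end{equation}
where $|{\mathbb S}^0|=2$.
The integral converges absolutely, since $|\sin(qy\cdot\zeta)|\le q|y||\zeta|$ and $(1-q^d)^{-(N+2)/d}$ is integrable on $(0,1)$.
Assume that $U$ is symmetric and $|U|^p$ is integrable.
Writing $\partial_1S(1-q^d)$ as a Fourier multiplier, we see that \eqref{eq:profile} is equivalent to
\begin{equation}
\label{eq:profile2}
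U(y)=-c_Nd\int_H\Phi_z^d(y)|U(z)|^p\,dz,\qquad c_N:=\frac{2|\Sp|}{(2\pi)^N}.
\end{equation}
Let $\Phi_z$ be defined by \eqref{eq:Phid} with the exponential replaced by the characteristic function of $\{|\zeta|<1\}$. Then
\begin{equation}
\label{eq:Phi}
\Phi_z(y)=\int_0^1q^{\kappa-1}(\partial_1P_z)(qy)\,dq,\qquad P_z(y):=\frac{F(y-z)+F(y+z)}2,
\end{equation}
where
$$
F(x):=\frac1{|\Sp|}\int_{|\zeta|<1}\cos(x\cdot\zeta)\,d\zeta.
$$
The functions $\Phi_{be_1}$ are symmetric. They will be our approximate profiles, up to a constant factor.

\begin{lemma}
\label{Lem:kernel}
For all $z,\tilde z\in\R^N$,
$$
\|\Phi_z\|_\kappa\le C,\qquad \|\Phi_z-\Phi_{\tilde z}\|_\kappa\le C|z-\tilde z|,\qquad
\|\Phi_z^d-\Phi_z\|_\kappa\le\frac{C(1+|z|)}d.
$$
\end{lemma}
\begin{proof}
We put $\zeta=\rho\theta$ with $\theta\in\Sp$, and $\xi=q\rho$. This gives
\begin{equation}
\label{eq:polar}
\Phi_z^d(y)=\frac1{|\Sp|}\int_{\Sp}\theta_1\int_0^\infty\xi^{\kappa-1}A^d(\xi,z\cdot\theta)\sin(\xi\,y\cdot\theta)\,d\xi\,d\theta,
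\end{equation}
where
$$
A^d(\xi,s):=-\int_\xi^\infty\rho^{N-\kappa}\cos(s\rho)\,e^{\xi^d-\rho^d}\,d\rho.
$$
The same formula holds for $\Phi_z$, with $A^d$ replaced by
$A(\xi,s):=-\int_{\min\{\xi,1\}}^1\rho^{N-\kappa}\cos(s\rho)\,d\rho$.

Let $a$ be absolutely continuous on $[0,\infty)$ with $a(\infty)=0$. Integration by parts gives
\begin{equation}
\label{eq:parts}
\int_0^\infty\xi^{\kappa-1}a(\xi)\sin(r\xi)\,d\xi=-\int_0^\infty a'(\xi)\Sigma(r,\xi)\,d\xi,
\qquad \Sigma(r,\xi):=\int_0^\xi\eta^{\kappa-1}\sin(r\eta)\,d\eta.
\end{equation}
The integrals $\int_0^x\eta^{\kappa-1}\sin\eta\,d\eta$ are nonnegative and bounded, uniformly in $x>0$ and $\kappa$. Hence
$$
(1+|r|)^\kappa|\Sigma|+|\partial_r\Sigma|+|\partial_r^2\Sigma|\le C(1+\xi)^3.
$$
Moreover $\int_{\Sp}(1+|y\cdot\theta|)^{-\kappa}\,d\theta\le C(1+|y|)^{-\kappa}$, because $\kappa\le1/2$.
Therefore the norm $\|\cdot\|_\kappa$ of any expression of the form \eqref{eq:polar}, with amplitude $a(\xi,\theta)$, is at most
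$$
C\sup_\theta\int_0^\infty(1+\xi)^3|\partial_\xi a(\xi,\theta)|\,d\xi.
$$
Since $\partial_\xi A=\xi^{N-\kappa}\cos(s\xi)$ for $\xi<1$ and $A=0$ for $\xi\ge1$, the first two inequalities follow.

We turn to the third one. We have $\partial_\xi A^d=\xi^{N-\kappa}\cos(s\xi)+d\,\xi^{d-1}A^d$.
For $\xi<1$ we have $|A^d|\le1-\xi+1/d$, and so
$$
\int_0^1|\partial_\xi(A^d-A)|\,d\xi\le\frac2d.
$$
For $\xi\ge1$ set $k(\rho):=\rho^{N+1-\kappa-d}\cos(s\rho)$. An integration by parts in the definition of $A^d$ yields
$$
\partial_\xi A^d=-\xi^{d-1}\int_\xi^\infty k'(\rho)e^{\xi^d-\rho^d}\,d\rho.
$$
Here $|k'(\rho)|\le(d+|s|)\xi^{N+1-d}$ and $\int_\xi^\infty e^{\xi^d-\rho^d}\,d\rho\le\xi^{1-d}/d$. Thus
$$
\int_1^\infty(1+\xi)^3|\partial_\xi A^d|\,d\xi\le\frac{8(1+|s|)}{d-N-5}\le\frac{16(1+|s|)}d.
$$
This proves the lemma.
\end{proof}

For $\kappa_0\in(0,1/2)$ we introduce the following condition on the approximate profiles.
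\begin{itemize}
\item[(C)]
There exist $c\in(0,1)$, $r_0>0$, and $R>0$ with the following property.
For each $\kappa\in[0,\kappa_0]$ there is an interval $[b_1,b_2]\subset(0,R]$, and
for each $b\in[b_1,b_2]$ there is $m(b)\in(r_0,R]$, such that $\Phi:=\Phi_{be_1}$ satisfies:
\begin{itemize}
\item[(i)] $\nabla\Phi(m(b)e_1)=0$, and $\Phi\ge2c$ and $\nabla^2\Phi\le-2cI$ in $B(m(b)e_1,r_0)$;
\item[(ii)] $|\Phi|\le\Phi(m(b)e_1)-3c$ in $\overline H\setminus B(m(b)e_1,r_0)$;
\item[(iii)] $m(b_1)\ge b_1+c$ and $m(b_2)\le b_2-c$.
\end{itemize}
\end{itemize}

\begin{lemma}
\label{Lem:1D}
Let $N=1$. Then condition~{\rm (C)} holds for every $\kappa_0\in(0,1/2)$.
\end{lemma}
\begin{proof}
Here $F(x)=\int_0^1\cos(x\rho)\,d\rho=\sin x/x$. For $x>0$ we have
$$
|F(x)|\le x^{-1},\qquad |F'(x)|\le x^{-1}+x^{-2},\qquad |F''(x)|\le x^{-1}(1+4x^{-4})^{\frac12}.
$$
The function $F$ is even and decreases on $[0,\pi]$, and
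\begin{equation}
\label{eq:F}
\begin{split}
&F(\pi/4)>0.9,\qquad F(1)>0.84,\qquad F(2)>0.45,\qquad F(5/2)<0.24,\\
&-0.25\le F\le0.16\quad\mbox{on}\quad[\pi,\infty).
\end{split}
\end{equation}

\noindent
\emph{Step 1. The range of $b$.}
Let $5/2\le b\le5\pi/4$ and set $M_\nu(b):=\int_0^1\xi^\nu\cos(b\xi)\,d\xi$.
On $(0,1)$ the function $\cos(b\xi)$ changes sign exactly once, from positive to negative, at $\xi_b:=\pi/(2b)$.
Hence $\xi_b^{-\nu}M_\nu(b)$ is decreasing in $\nu$.
We have $M_0(b)=F(b)<0$ for $b>\pi$.
The inequality $\cos x\ge1-x^2/2+x^4/24-x^6/720$ gives
$$
M_{1/2}(5/2)\ge\frac23-\frac{(5/2)^2}{7}+\frac{(5/2)^4}{132}-\frac{(5/2)^6}{5400}>0.02.
$$
So, for each $\kappa\in[0,1/2]$, the function $M_\kappa$ is positive at $5/2$ and negative on $(\pi,5\pi/4]$.
Let $b_1$ be its largest zero in $(5/2,\pi]$, and let $b_2:=5\pi/4$.
If $b\in[b_1,b_2]$, then $(\kappa,b)$ belongs to the compact set
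$$
Z:=\{(\kappa,b)\in[0,1/2]\times[5/2,5\pi/4]\,:\,M_\kappa(b)\le0\}.
$$

In Steps 2--4 we fix $(\kappa,b)\in Z$ and write $\Phi=\Phi_b$, $P=P_b$, and $A=A(\cdot,b)$.
By \eqref{eq:Phi} and \eqref{eq:polar}, for $y>0$,
\begin{equation}
\label{eq:rep}
\Phi(y)=y^{-\kappa}\int_0^ys^{\kappa-1}P'(s)\,ds=\int_0^1\xi^{\kappa-1}A(\xi)\sin(y\xi)\,d\xi,
\qquad y\Phi'+\kappa\Phi=P'.
\end{equation}
Since $1-\kappa\ge\kappa$, we have $A(0)=-M_{1-\kappa}(b)\ge0$.
The function $A$ first increases and then decreases to $A(1)=0$, so that $A>0$ in $(0,1)$. Consequently
\begin{equation}
\label{eq:concave}
\Phi'(0)>0,\qquad\mbox{and}\qquad \Phi>0,\quad\Phi''<0\quad\mbox{in}\quad(0,\pi].
\end{equation}

\noindent
\emph{Step 2. The first maximum.}
Let $\pi\le y\le b+1$. Then $|y-b|\le1$ and $y+b\ge5$. Thus
$$
F''(y-b)=-\int_0^1\rho^2\cos((y-b)\rho)\,d\rho\le-\frac13+\frac1{10},\qquad |F''(y+b)|<0.21,
$$
and so $y\Phi''+(1+\kappa)\Phi'=P''<0$.
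Together with \eqref{eq:concave}, this shows that $\Phi''<0$ at every zero of $\Phi'$ in $(0,b+1]$.
Hence there is at most one such zero.

For $1\le x\le2$ we have $-F'(x)\ge x/3-x^3/30\ge0.3$, while $|F'(x)|<0.2$ for $x\ge6$.
So $P'<0$ on $[b+1,b+2]$.
For $s\ge b+2$ we have $2P(s)\le\frac12+\frac17<0.84-\frac16\le2P(b+1)$. Therefore
\begin{equation}
\label{eq:Pmax}
P'(b+1)<0,\qquad P(s)\le P(b+1)\quad\mbox{for}\quad s\ge b+1.
\end{equation}
If $\Phi'$ had no zero in $(0,b+1)$, then $\Phi$ and $\Phi'$ would be nonnegative at $b+1$.
By \eqref{eq:rep} this contradicts \eqref{eq:Pmax}.
Thus there exists $m\in(0,b+1)$ such that
\begin{equation}
\label{eq:m}
\Phi'>0\ \mbox{ in }\ [0,m),\qquad \Phi''(m)<0,\qquad \Phi'<0\ \mbox{ in }\ (m,b+1].
\end{equation}
Integrating by parts and using \eqref{eq:Pmax}, we get $\int_{b+1}^ys^{\kappa-1}P'(s)\,ds\le0$ for $y\ge b+1$. Hence
\begin{equation}
\label{eq:upper}
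\Phi(y)\le\max\{\Phi(b+1),0\},\qquad y\ge b+1.
\end{equation}

\noindent
\emph{Step 3. We prove that $\Phi(m)>0.085$.}
Let $0<y\le\pi$. By concavity, $\int_0^y\Phi\,ds\ge y\Phi(y)/2$. So \eqref{eq:rep} gives
$$
P(y)-P(0)=y\Phi(y)-(1-\kappa)\int_0^y\Phi\,ds\le\frac34\,y\Phi(y).
$$
If $b\le\pi$, we take $y=b$. Then $P(b)-P(0)=\frac12+\frac12F(2b)-F(b)\ge0.4-F(b)$.
The function $(0.4-F(b))/b$ increases on $[5/2,\pi]$, since its derivative has the sign of $2F(b)-\cos b-0.4>0$.
Hence $\Phi(b)\ge\frac43\cdot\frac{0.16}{2.5}>0.085$.
If $b\ge\pi$, we take $y=\pi$.
Then $F(b+\pi)\ge0$ and $P(0)=F(b)\le0$, so that $P(\pi)-P(0)\ge F(\pi/4)/2$.
Hence $\Phi(\pi)\ge\frac43\cdot\frac{0.45}\pi>0.085$.
In both cases the claim follows from \eqref{eq:m}.
\smallskip

\noindent
\emph{Step 4. We prove that $\Phi>-0.08$ on $[0,\infty)$.}
By \eqref{eq:concave} it suffices to consider $y\ge\pi$.
From \eqref{eq:parts} and the dominated convergence theorem we obtain
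$$
\lim_{y\to\infty}y^\kappa\Phi(y)=A(0)\int_0^\infty\eta^{\kappa-1}\sin\eta\,d\eta\ge0.
$$
Then \eqref{eq:rep} implies that
$$
\Phi(y)\ge-y^{-\kappa}\int_y^\infty s^{\kappa-1}P'(s)\,ds
=(1-\kappa)y^{-\kappa}\int_y^\infty s^{\kappa-2}(P(y)-P(s))\,ds
\ge-\frac1y\sup_{s\ge y}\,(P(s)-P(y)).
$$
Let $s\ge y$. We have $F(s+b)-F(y+b)\le2/(y+b)$ and $y-b\ge-\pi/4$.
By \eqref{eq:F}, the difference $F(s-b)-F(y-b)$ is at most $0.1$ if $y\le b+2$, and at most $0.41$ if $y\ge b+2$.
In these two cases we find, respectively,
$$
\Phi(y)\ge-\frac{0.1+2/5.6}{2\pi}>-0.08,\qquad \Phi(y)\ge-\frac{0.41+2/7}{9}>-0.08.
$$

\noindent
\emph{Step 5. Conclusion.}
By \eqref{eq:m}, the point $m$ depends continuously on $(\kappa,b)\in Z$.
Since $Z$ is compact, there exist $r_0>0$ and $c>0$ such that
$[m-r_0,m+r_0]\subset(0,b+1)$ and (i) holds on all of $Z$.
Outside $(m-r_0,m+r_0)$, Steps 2 and 4 give
$|\Phi(y)|\le\max\{\Phi(m-r_0),\Phi(m+r_0),0.08\}$ for $y\ge0$.
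By Step 3 this yields (ii), after we decrease $c$.

It remains to prove (iii). Set $Q(\xi):=\int_0^\xi\eta^\kappa\cos(b\eta)\,d\eta$, so that $A'=\xi^{1-2\kappa}Q'$.
Two integrations by parts give
\begin{equation}
\label{eq:key}
\Phi'(b)=\int_0^1Q'A\,d\xi=-\int_0^1\xi^{1-2\kappa}QQ'\,d\xi
=\Big(\frac12-\kappa\Big)\int_0^1\xi^{-2\kappa}Q^2\,d\xi-\frac12M_\kappa(b)^2.
\end{equation}
Hence $m>b$ on the compact set $\{(\kappa,b)\in Z:\kappa\le\kappa_0,\ M_\kappa(b)=0\}$, which contains $(\kappa,b_1)$.
For $b=b_2$ we have $P'(b)=F'(5\pi/2)/2<0$.
If $m\ge b$, then $b\Phi'(b)+\kappa\Phi(b)\ge0$, contrary to \eqref{eq:rep}.
Thus $m<b$ for $b=b_2$ and all $\kappa\in[0,1/2]$.
By compactness (iii) holds, after we decrease $c$ once more.
\end{proof}

Observe that \eqref{eq:key} gives $\Phi'(b)<0$ for every $b$ if $\kappa>1/2$.
This agrees with Proposition~\ref{Prop:global}.

\begin{lemma}
\label{Lem:ND}
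Let $N\ge2$. Then condition~{\rm (C)} holds for all sufficiently small $\kappa_0>0$.
\end{lemma}
\begin{proof}
The function $F$ is a positive multiple of $|x|^{-N/2}J_{N/2}(|x|)$, where $J_\nu$ is the Bessel function.
Hence $|\nabla^jF(x)|\le C_j(1+|x|)^{-3/2}$ for all $j$, and $(\partial_1F)(re_1)$ takes both signs for arbitrarily large $r$.
By its definition, $F$ satisfies $|F(x)|<F(0)$ for $x\ne0$ and $\nabla^2F(0)<0$.

First let $\kappa=0$. We claim that
\begin{equation}
\label{eq:largeb}
\sup_{y\in\overline H}\big|2b\,\Phi_{be_1}(y)-F(y-be_1)\big|\le Cb^{-\frac12}\log b,\qquad b\ge4.
\end{equation}
Write $y=r\omega$ with $|\omega|=1$ and $\omega_1\ge0$, and let $P=P_{be_1}$. Then
$\Phi_{be_1}(y)=\int_0^r(\partial_1P)(s\omega)\,ds/s$.
Since $\nabla P(0)=0$, we have $|(\partial_1P)(s\omega)|\le Cb^{-3/2}\min\{s,1\}$ for $s\le b/2$.
So the range $s\le b/2$ contributes $O(b^{-3/2}\log b)$. This proves \eqref{eq:largeb} for $r\le b/2$.

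Let $r>b/2$. Since $|s\omega+be_1|\ge s$, the term $F(\cdot+be_1)$ contributes $O(b^{-3/2})$ in the range $s\ge b/2$.
For the other term set $x(s):=s\omega-be_1$. Then $e_1=(s\omega-x(s))/b$, and so
$$
\frac bs\,(\partial_1F)(x(s))=\frac{d}{ds}F(x(s))-\frac1s\,x(s)\cdot\nabla F(x(s)).
$$
As $|x(s)|\ge|s-b|$, we have $F(x(b/2))=O(b^{-3/2})$ and
$$
\int_{b/2}^\infty\frac{|x(s)\cdot\nabla F(x(s))|}s\,ds\le C\int_{b/2}^\infty\frac{ds}{s(1+|s-b|)^{1/2}}\le Cb^{-\frac12}.
$$
Thus \eqref{eq:largeb} follows.

The function $2b\,\Phi_{be_1}-F(\cdot-be_1)+F(\cdot+be_1)$ is odd in $y_1$.
By \eqref{eq:largeb} it tends to zero uniformly on $\R^N$ as $b\to\infty$.
Its Fourier transform is supported in the closed unit ball.
By Bernstein's inequality its derivatives also tend to zero uniformly.

Choose $r_0>0$ and $c_1>0$ such that $F\ge4c_1$ and $\nabla^2F\le-4c_1I$ in $B(0,2r_0)$,
and $|F|\le F(0)-8c_1$ outside $B(0,r_0/2)$.
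Next fix $2r_0<b_1<b_2$ with
\begin{equation}
\label{eq:signs}
(\partial_1F)(2b_1e_1)>0>(\partial_1F)(2b_2e_1).
\end{equation}
We take $b_1$ so large that, for all $b\in[b_1,b_2]$, the function $W(x):=2b\,\Phi_{be_1}(be_1+x)$ satisfies
\begin{equation}
\label{eq:W}
\sup_{x_1\ge-b}\big(|W|-|F|\big)<c_1,\qquad \sup_{B(0,2r_0)}\big(|W-F|+|\nabla^2(W-F)|\big)<c_1.
\end{equation}
These inequalities persist for small $\kappa>0$, uniformly in $b\in[b_1,b_2]$.
Indeed, $\Phi_{be_1}$ is continuous in $(\kappa,b)$ with values in $C^2_{\rm loc}(\R^N)$.
Moreover $r^\kappa\Phi_{be_1}(r\omega)=\int_0^rs^{\kappa-1}(\partial_1P)(s\omega)\,ds$ converges as $\kappa\to0$,
uniformly in $r$, $\omega$, and $b$, because $|(\partial_1P)(s\omega)|\le C\min\{s,s^{-3/2}\}$.

By \eqref{eq:W}, the maximum of $|W|$ over $\{x_1\ge-b\}$ is attained at a unique point, which lies in $B(0,r_0/2)$.
By symmetry this point has the form $(m(b)-b)e_1$.
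Conditions (i) and (ii) follow from \eqref{eq:W} for any $c\le\min\{c_1/(2b_2),1/2\}$.
Finally, for $\kappa=0$,
$$
(\partial_1\Phi_{be_1})(be_1)=\int_0^1(\partial_1^2P)(qbe_1)\,dq=\frac1{2b}(\partial_1F)(2be_1).
$$
By \eqref{eq:signs}, for small $\kappa$ this derivative is positive at $b=b_1$, negative at $b=b_2$, and bounded away from zero at both points.
In $B(be_1,2r_0)$ the function $\Phi_{be_1}$ is concave and has bounded second derivatives.
Hence (iii) holds for small $c$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:3}}

By Lemmas~\ref{Lem:1D} and \ref{Lem:ND} we may assume condition~(C).
In this section the constants may depend on $N$ and on the constants in (C).
Let $0<\kappa\le\kappa_0$. Note that $p\ge2d-1$, so that $p$ is large when $d$ is large. Set
$$
{\mathcal K}:=\{\psi\in C^1(\R^N)\,:\,\psi\mbox{ is symmetric},\ \|\psi\|_\kappa\le c^2\}.
$$
This is a convex and compact subset of $C(\R^N)$ with the topology of locally uniform convergence.
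For $(b,\psi)\in[b_1,b_2]\times{\mathcal K}$ define
$$
V:=\Phi_{be_1}+\psi,\qquad \Lambda:=\int_H|V|^p\,dz,\qquad d\mu:=\Lambda^{-1}|V(z)|^p\,dz\quad\mbox{on}\quad H.
$$
By Lemma~\ref{Lem:kernel} we have $\|V\|_\kappa\le C$.
Since $\kappa p>d-1>N+1$, the function $(1+|z|)|V|^p$ is integrable, and $\Lambda>0$ by (i).
The probability measure $\mu$ is invariant under $z\mapsto\bar z$, so its barycenter has the form $\hat be_1$. Set
$$
\Psi(b,\psi):=\Big(\min\{\max\{\hat b,b_1\},b_2\},\ \int_H\Phi_z^d\,d\mu(z)-\Phi_{\hat be_1}\Big).
$$
The second component is symmetric, because $\Phi^d_z$ is odd and $\Phi^d_{\bar z}(\bar y)=\Phi^d_z(y)$.
By Lemma~\ref{Lem:kernel} and the dominated convergence theorem, $\Psi$ is continuous with values in $\R\times C(\R^N)$.

\begin{lemma}
\label{Lem:conc}
For any $\epsilon\in(0,c/4)$ there exists $d_0$, independent of $\kappa$, $b$, and $\psi$, such that for $d\ge d_0$
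$$
|\hat b-m(b)|<c,\qquad \int_H|z-\hat be_1|\,d\mu(z)\le4\epsilon.
$$
\end{lemma}
\begin{proof}
Let $B:=B(m(b)e_1,r_0)$.
By (i) and (ii), we have $V\ge c$ and $\nabla^2V\le-cI$ a.e.\ in $B$, and
$|V|\le V(m(b)e_1)-c$ in $\overline H\setminus B$.
Hence $|V|$ attains its maximum $V_*\in[c,C]$ over $\overline H$ at a point $y_*\in B$, and
$$
V(y)\le V_*-\frac c2|y-y_*|^2,\qquad y\in B.
$$
Since $|\nabla\Phi_{be_1}(y_*)|=|\nabla\psi(y_*)|\le c^2$, condition (i) also gives $|y_*-m(b)e_1|\le c/2$.

Let $z\in H$ and $|z-y_*|\ge\epsilon$. The preceding bounds show that
$$
|V(z)|/V_*\le\vartheta,\qquad |V(z)|/V_*\le C_1(1+|z|)^{-\kappa},
$$
where $\vartheta=\vartheta(\epsilon)\in(0,1)$ and $C_1\ge1$ are independent of $d$, $\kappa$, $b$, and $\psi$.
We use the second bound for the power $k:=(N+2)/\kappa$, and the first one for the remaining power $p-k$.
Since $k\le(N+2)p/(d-1)\le p/2$, we obtain
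$$
\Big(\frac{|V(z)|}{V_*}\Big)^p\le\vartheta^{\frac p2}C_1^{\frac{(N+2)p}{d-1}}(1+|z|)^{-N-2}\le\vartheta^{\frac p4}(1+|z|)^{-N-2}
$$
for large $d$.
On the other hand, $V\ge V_*(1-C/p)$ in $B(y_*,1/p)$, and at least half of this ball lies in $H$.
So $\Lambda\ge C^{-1}p^{-N}V_*^p$ for large $d$. It follows that
$$
\int_H|z-y_*|\,d\mu(z)\le\epsilon+Cp^N\vartheta^{\frac p4}\le2\epsilon
$$
for large $d$. In particular $|\hat be_1-y_*|\le2\epsilon$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{Thm:3}}]
By Lemmas~\ref{Lem:kernel} and \ref{Lem:conc},
$$
\Big\|\int_H\Phi_z^d\,d\mu(z)-\Phi_{\hat be_1}\Big\|_\kappa
\le\frac Cd\int_H(1+|z|)\,d\mu+C\int_H|z-\hat be_1|\,d\mu\le\frac Cd+C\epsilon.
$$
We fix $\epsilon$ small and then $d_0$ large, so that the right-hand side is at most $c^2$ for $d\ge d_0$.
Then $\Psi$ maps $[b_1,b_2]\times{\mathcal K}$ into itself.
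By the Schauder--Tychonoff theorem it has a fixed point $(b,\psi)$.

If $\hat b<b_1$, then $b=b_1$. In this case Lemma~\ref{Lem:conc} and (iii) give $\hat b>m(b_1)-c\ge b_1$, a contradiction.
The case $\hat b>b_2$ is excluded in the same way. Hence $\hat b=b$, and
$$
V=\Phi_{be_1}+\psi=\frac1\Lambda\int_H\Phi_z^d\,|V(z)|^p\,dz.
$$
Then $U:=-(c_Nd\Lambda)^{-1/(p-1)}V$ satisfies \eqref{eq:profile2}.
It is symmetric, it is not identically zero, and $\|U\|_\kappa<\infty$. So $U$ is a profile.
\end{proof}

\section{Proofs of Theorems~\ref{Thm:1}, \ref{Thm:2}, and \ref{Thm:4}}

Let $p>d\ge2$, so that $\kappa<1$, $\beta<1/2$, and $\beta p<1$.
Let $U$ be a profile and let $u_*$ be as in \eqref{eq:ustar}.
From now on constants may depend on $d$, $p$, $U$, $\lambda$, $\gamma$, and $g$. We write $f(s):=|s|^p$ and
$$
\D[h](t):=\int_0^t\partial_1S(t-s)h(s)\,ds,\qquad
\D_\gamma[h](t):=\int_0^t(-\Delta)^{\frac\gamma2}S(t-s)h(s)\,ds.
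$$
Let $X$ be the space of continuous functions on $\R^N$ vanishing at infinity, with the supremum norm $\|\cdot\|$.
If $g$ is even, we let $X$ be the subspace of functions odd in $x_1$; all the operations below then preserve this symmetry.
For $\delta>0$ let $Y$ be the Banach space of all $w\in C([0,1);X)$ such that
$$
\|w\|_Y:=\sup_{0\le t<1}(1-t)^{\beta-\delta}\|w(t)\|<\infty.
$$

\begin{lemma}
\label{Lem:linear}
There exist $\delta\in(0,\beta/2)$, a finite-dimensional space $E\subset C_c^\infty(\R^N)\cap X$,
and a bounded linear map ${\mathcal L}:Y\to E\times Y$ such that $(\varphi,w)={\mathcal L}e$ satisfies
\begin{equation}
\label{eq:lin}
w(t)=S(t)\varphi-\D[f'(u_*)w](t)+e(t),\qquad 0\le t<1.
\end{equation}
\end{lemma}
\begin{proof}
The coefficient $f'(u_*)$ is bounded on compact time intervals.
Hence, for any $\varphi\in X$ and $e\in C([0,1);X)$, equation~\eqref{eq:lin} has a unique solution $w\in C([0,1);X)$. Set
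$$
t_n:=1-2^{-n},\qquad [R_nh](y):=2^{-n\beta}h(2^{-\frac nd}y).
$$
Define a bounded operator $\M$ on $X$ by $\M\varphi:=R_1w(1/2)$, where $w$ solves \eqref{eq:lin} with $e=0$.
Let $\M_0:=R_1S(1/2)$. Then $\M_0^n=R_nS(t_n)$, so the spectral radius of $\M_0$ is at most $2^{-\beta}$.

The operator $\M-\M_0$ is compact.
Indeed, if $\|\varphi\|\le1$, then $|f'(u_*)w|\le C(1+|x|)^{1-d}$ for $t\le1/2$.
So the functions $\D[f'(u_*)w](1/2)$ tend to zero at infinity, uniformly in $\varphi$.
They are also equicontinuous, since $\partial_1G\in L^1(\R^N\times(0,1/2))$ and translations are continuous in $L^1$.

By the analytic Fredholm theorem, the spectrum of $\M$ in $\{|z|>2^{-\beta}\}$ consists of isolated eigenvalues of finite algebraic multiplicity.
Choose $\delta\in(0,\beta/2)$ such that the circle $|z|=2^{-\delta}$ does not meet the spectrum.
Let $\Pi$ be the Riesz projection for the part of the spectrum outside this circle.
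It is real and has finite rank. Let $\M_+$ be the restriction of $\M$ to $\Pi X$.
For some $\delta_-<\delta<\delta_+$ we have
\begin{equation}
\label{eq:dich}
\|\M_+^{-n}\Pi\|\le C2^{n\delta_-},\qquad \|\M^n(I-\Pi)\|\le C2^{-n\delta_+},\qquad n\ge0.
\end{equation}
By density there exists a subspace $E\subset C_c^\infty(\R^N)\cap X$ such that $\Pi:E\to\Pi X$ is bijective.

Now let $e\in Y$ and $\varphi\in E$, and let $w$ solve \eqref{eq:lin}. For $0\le\tau\le1/2$ set
$$
w_n(\tau):=R_n(w-e)(t_n+2^{-n}\tau),\qquad e_n(\tau):=R_ne(t_n+2^{-n}\tau),\qquad \varphi_n:=w_n(0).
$$
Then $\varphi_0=\varphi$, $\varphi_{n+1}=R_1w_n(1/2)$, and $\|e_n(\tau)\|\le C2^{-n\delta}\|e\|_Y$.
Since $u_*$ is self-similar, we have
$$
w_n(\tau)=S(\tau)\varphi_n-\D[f'(u_*)(w_n+e_n)](\tau),\qquad 0\le\tau\le1/2.
$$
Consequently $\varphi_{n+1}=\M\varphi_n+h_n$, where $h_n$ is linear in $e$ and independent of $\varphi$, and
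$$
\|h_n\|\le C2^{-n\delta}\|e\|_Y,\qquad \sup_{0\le\tau\le1/2}\|w_n(\tau)\|\le C\big(\|\varphi_n\|+2^{-n\delta}\|e\|_Y\big).
$$
We determine $\varphi\in E$ by $\Pi\varphi=-\sum_{k\ge0}\M_+^{-k-1}\Pi h_k$. Then
$$
\varphi_n=\M^n(I-\Pi)\varphi+\sum_{k<n}\M^{n-1-k}(I-\Pi)h_k-\sum_{k\ge n}\M_+^{n-1-k}\Pi h_k.
$$
By \eqref{eq:dich} we obtain $\|\varphi_n\|\le C2^{-n\delta}\|e\|_Y$ for all $n\ge0$.
Hence $\|\varphi\|+\|w\|_Y\le C\|e\|_Y$.
\end{proof}

We fix $\delta$ as in Lemma~\ref{Lem:linear} and record three estimates.
In the first one, $\|\cdot\|_Y$ denotes the same weighted norm for functions which need not vanish at infinity.
For $s<t<1$, by \eqref{eq:exp},
$$
(t-s)^{-\frac1d}(1-s)^{-\beta p+2\delta}\le(1-t)^{-\beta+\delta}(t-s)^{-1+\delta}.
$$
Furthermore $\gamma/d+\beta<1$. Thus \eqref{eq:S} implies that
\begin{align}
\label{eq:D1}
\|\D[h]\|_Y&\le C\sup_s\,(1-s)^{\beta p-2\delta}\|h(s)\|,\\
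\label{eq:D2}
\sup_t\|\D_\gamma[h](t)\|&\le C\sup_s\,(1-s)^{\beta}\|h(s)\|.
\end{align}
If $h(s)$ vanishes in $B(x,\rho)$ for all $s$, then \eqref{eq:tail} and $\beta p<1$ give
\begin{equation}
\label{eq:D3}
|\D[h](x,t)|\le\frac C\rho\sup_s\,(1-s)^{\beta p}\|h(s)\|.
\end{equation}

\begin{proof}[Proof of Theorem~{\rm\ref{Thm:4}}]
\emph{Step 1. Scaling.}
Let $\ell:=T^{1/d}\le1$ and replace $u$ by $\ell^\kappa u(\ell x,\ell^dt)$.
The blow-up time becomes $1$, and the period becomes $L:=1/\ell$ if $\Omega=\T^N$.
The number $\lambda$ and the function $g$ are replaced by
$\lambda_\ell:=\ell^{d-\gamma}\lambda$ and $g_\ell(s):=\ell^{\kappa p}g(\ell^{-\kappa}s)$. They satisfy
\begin{equation}
\label{eq:small}
|\lambda_\ell|\le C\ell^\kappa,\qquad |g_\ell'(s)|\le C\ell^\kappa(1+|s|)^{p-2}.
\end{equation}
In the periodic case let $\mathcal Q:=[-L/2,L/2)^N$, and let $h^\#$ be the periodic extension of $h|_{\mathcal Q}$.
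Let $\chi$ be continuous and even in $x_1$, with $0\le\chi\le1$, $\chi=1$ in $\mathcal Q$, and $\chi=0$ outside $\frac54\mathcal Q$.
If $\Omega=\R^N$, we set $L:=\infty$, $\mathcal Q:=\R^N$, $h^\#:=h$, and $\chi:=1$.
\smallskip

\noindent
\emph{Step 2. A fixed point problem.}
Let $\epsilon\in(0,1)$, and choose $\phi_0\in C_c^\infty(\R^N)\cap X$ with $\|\phi_0-U\|\le\epsilon^2$.
Let $\ell$ be so small that $\ell^\kappa\le\epsilon^2$ and that $\phi_0$ and all elements of $E$ are supported in $\frac12\mathcal Q$.
For $(\varphi,w)$ in the closed ball of radius $\epsilon$ in $E\times Y$, set $\phi_1:=\phi_0+\varphi$, $v:=u_*+w$, and
\begin{align*}
e(\varphi,w):={}&S(t)(\phi_0-U)-\D\big[f(v)-f(u_*)-f'(u_*)w\big]\\
&+\chi\Big\{\D[g_\ell(v^\#)]+\lambda_\ell\D_\gamma[v^\#]+S(t)(\phi_1^\#-\phi_1)-\D[f(v^\#)-f(v)]\Big\}.
\end{align*}
This function belongs to $C([0,1);X)$. We claim that
\begin{equation}
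\label{eq:contr}
\|e(\varphi,w)\|_Y\le C\epsilon^2,\qquad
\|e(\varphi,w)-e(\tilde\varphi,\tilde w)\|_Y\le C\epsilon\big(\|\varphi-\tilde\varphi\|+\|w-\tilde w\|_Y\big),
\end{equation}
where $C$ is independent of $\epsilon$ and $\ell$.

We check the six terms in order. Note that $|v|,|v^\#|\le C(1-t)^{-\beta}$.
The first term is bounded by $C\epsilon^2$ and does not depend on $(\varphi,w)$.
In the second term, the argument of $\D$ is bounded by $C\epsilon^2(1-t)^{-\beta p+2\delta}$.
Its difference for $w$ and $\tilde w$ is bounded by $C\epsilon(1-t)^{-\beta p+2\delta}\|w-\tilde w\|_Y$.
So \eqref{eq:D1} applies.
The third and fourth terms are controlled by \eqref{eq:small}, \eqref{eq:D1}, and \eqref{eq:D2}, since $2\delta<\beta$.

The last two terms occur only in the periodic case. The set
$$
{\mathcal O}:=\bigcup_{k\in\Z^N\setminus\{0\}}\Big(kL+\frac12\mathcal Q\Big)
$$
has distance at least $L/8$ from the support of $\chi$, and $1/L\le\epsilon^2$.
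The function $\phi_1^\#-\phi_1$ is supported in ${\mathcal O}$, so the fifth term is controlled by \eqref{eq:tail}.
The function $f(v^\#)-f(v)$ vanishes in $\mathcal Q$. Its part in ${\mathcal O}$ is controlled by \eqref{eq:D3}.
Outside $\mathcal Q\cup{\mathcal O}$, Lemma~\ref{Lem:ss} gives
$$
|v|+|v^\#|\le CL^{-\kappa}+2\epsilon(1-t)^{-\beta+\delta}\le C\epsilon(1-t)^{-\beta+\delta}.
$$
Since $p\ge2$, this part is controlled by \eqref{eq:D1}. Thus \eqref{eq:contr} holds.

We now fix $\epsilon$ small. By \eqref{eq:contr}, the map $(\varphi,w)\mapsto{\mathcal L}e(\varphi,w)$ is a contraction of the ball.
For its fixed point we add \eqref{eq:lin} to the identity $u_*=S(t)U-\D[f(u_*)]$ and obtain
$$
v=S(t)\phi_1^\#-\D[f(v^\#)]+\D[g_\ell(v^\#)]+\lambda_\ell\D_\gamma[v^\#]\qquad\mbox{in}\quad\mathcal Q\times[0,1).
$$
The right-hand side is continuous, and it is periodic if $L<\infty$. So it equals $v^\#$ everywhere.
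Hence $v^\#$ solves the rescaled equation with the smooth initial function $\phi_1^\#$,
and $|v^\#-u_*|\le\epsilon(1-t)^{-\beta+\delta}$ in $\mathcal Q$.
Undoing the scaling, we obtain \eqref{eq:asym}.
\smallskip

\noindent
\emph{Step 3. Boundedness away from the origin.}
Let $|x|_\#$ be the distance from $x$ to $L\Z^N$, or to the origin if $L=\infty$.
Assume that, for some $a\in[0,\beta)$,
\begin{equation}
\label{eq:boot}
|v^\#(x,t)|\le C_\rho(1-t)^{-a}\qquad\mbox{for}\quad|x|_\#\ge\rho,\ \mbox{ for every }\rho>0.
\end{equation}
By Lemma~\ref{Lem:ss} this is true for $a=\beta-\delta$.
Let $|x|_\#\ge2\rho$. We split $f(v^\#)-g_\ell(v^\#)$ into its parts in $\{|\cdot|_\#<\rho\}$ and $\{|\cdot|_\#\ge\rho\}$.
By \eqref{eq:D2}, \eqref{eq:D3}, and \eqref{eq:boot},
$$
|v^\#(x,t)|\le C_\rho+C_\rho\int_0^t(t-s)^{-\frac1d}(1-s)^{-ap}\,ds.
$$
Here $ap=1-1/d+\beta-p(\beta-a)$ and $p>2$.
Hence \eqref{eq:boot} holds with $a$ replaced by $\max\{\beta-2(\beta-a),0\}$.
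After finitely many steps we reach $a=0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~{\rm\ref{Thm:1}} and {\rm\ref{Thm:2}}]
Theorem~\ref{Thm:1}~(a) is contained in Proposition~\ref{Prop:global}.
If $K\ge1$ and $p\ge Kp_*$, then $\kappa\le N/(2K)$.
So Theorem~\ref{Thm:3} applies with $K=1+\epsilon$ if $N=1$, and with $K=N/(2\kappa_0)$ if $N\ge2$.
It gives a profile $U$ for all large $d$.
We apply Theorem~\ref{Thm:4} with $\lambda=0$ and $g=0$.
By \eqref{eq:asym}, we have $(T-t)^\beta\|u(t)\|_{L^\infty}\to\|U\|_{L^\infty}>0$ as $t\to T$.
\end{proof}

\section{Applications}

In this section we fix $\epsilon>0$, and $d_0$ is as in Theorem~\ref{Thm:1}.

\subsection{Hyperviscous Hamilton--Jacobi equations}
Consider
\begin{equation}
\tag{HJ}
\partial_tw+(-\Delta)^{\frac d2}w=|\nabla w|^p,\qquad x\in\Omega,\ t>0.
\end{equation}
Local solutions are constructed in \cite[Section~7.2]{IKO}, where it is noted that they are global if $1<d\le2$.
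For $d=4$ and $p>2$, singularities in a bounded domain were found in \cite{BBT}.
We show that, for large $d$, the gradient can blow up without any boundary.

\begin{theorem}
Let $\Omega=\R$, or $\Omega=\T^N$ with $N\ge1$. Let $d\ge d_0$ and $p\ge(1+\epsilon)(2d-1)$.
Then {\rm (HJ)} has a solution $w$ in $\Omega\times[0,T)$, with $T<\infty$ and $w(0)\in C_c^\infty(\Omega)$, such that
$$
\sup_{0\le t<T}\|w(t)\|_{L^\infty}<\infty,\qquad \lim_{t\to T}\,(T-t)^\beta\|\nabla w(t)\|_{L^\infty}\in(0,\infty).
$$
\end{theorem}
\begin{proof}
Let $u$ be a one-dimensional solution to (P) given by Theorems~\ref{Thm:3} and \ref{Thm:4}, with odd initial function $\phi$.
Since $\phi$ has mean zero, there exists $w_0\in C_c^\infty$ on $\R$ or $\T$ with $w_0'=-\phi$. Set
$$
w(t):=S(t)w_0+\int_0^tS(t-s)|u(s)|^p\,ds.
$$
Then $\partial_xw=-u$, and so $w$ solves (HJ). It is bounded because $\beta p<1$.
On $\T^N$ we regard $w$ as a function of $x_1$.
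\end{proof}

\subsection{Modified Kuramoto--Sivashinsky equations}
The equation
\begin{equation}
\tag{mKS}
\partial_tu+(-\Delta)^{2l}u-(-\Delta)^lu+{\bf a}\cdot\nabla|u|^p=0,\qquad x\in\R^N,\ t>0,
\end{equation}
where $l\in\{1,2,\dots\}$ and ${\bf a}\in\R^N\setminus\{0\}$, is the model proposed in \cite{GMP}.
Its solutions satisfy $\|u(t)\|_{L^2}\le e^{t/4}\|u(0)\|_{L^2}$.
After a rotation and a multiplication of $u$ by a constant, it becomes (E) with $d=4l$, $\gamma=2l$, $\lambda=1$, and $g=0$.
Theorems~\ref{Thm:3} and \ref{Thm:4} therefore give:

\begin{theorem}
Assume that $d=4l$ and $p$ satisfy the hypotheses of Theorem~{\rm\ref{Thm:1}~(b)} if $N=1$,
and those of Theorem~{\rm\ref{Thm:2}} if $N\ge2$.
Then {\rm (mKS)} has a solution with initial function in $C_c^\infty(\R^N)$ which blows up in finite time.
\end{theorem}

\subsection{The vanishing hyperviscosity method}
The convergence theorem of \cite{Tadmor} concerns bounded solutions to
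\begin{equation}
\tag{V}
\partial_tu+\partial_xf(u)=-\nu(-\partial_x^2)^ku,\qquad x\in\R,\ t>0,
\end{equation}
where $f''>0$ and $\nu\to+0$.
For $k=1$ the maximum principle bounds the solutions in terms of the data.
For large $k$ there is no such bound in general, even if the total variation of the data is controlled.

\begin{theorem}
Let $k$ be an integer with $2k\ge d_0$, let $p\ge(1+\epsilon)(4k-1)$ be an even integer, and let $f(u)=u^p+u^2$.
Then there exists a family $\{\phi_\nu\}_{0<\nu\le1}\subset C_c^\infty(\R)$, bounded in $L^1\cap L^\infty\cap BV$,
such that the solution to {\rm (V)} with $u(0)=\phi_\nu$ blows up at a time $T_\nu$, and $T_\nu\to0$ as $\nu\to0$.
\end{theorem}
\begin{proof}
Theorems~\ref{Thm:3} and \ref{Thm:4}, with $d=2k$, $\lambda=0$, and $g(s)=-s^2$,
give a solution $u$ to (V) with $\nu=1$ which blows up at a time $T$.
For $\ell:=\nu^{1/(2k-1)}$, the function $u(x/\ell,t/\ell)$ solves (V) and blows up at the time $\ell T$.
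Its initial function has the same supremum and the same total variation as $u(0)$, and its $L^1$ norm is $\ell\|u(0)\|_{L^1}$.
\end{proof}

\end{document}
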